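\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\U}{\mathcal{U}}
\title{A sharp density bound for matroids with no long line minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Let $M$ be a simple matroid of rank $r\geq 4$ with no $(\ell+2)$-point line as a minor, and let $q$ be the largest prime power not exceeding $\ell$. We show that if $\ell\geq 10^6$ then $M$ has at most $(q^r-1)/(q-1)$ points, with equality only for $\PG(r-1,q)$. This solves Kung's extremal problem for such $\ell$ in every rank from four upwards. The bound was previously known when $r$ is sufficiently large in terms of $\ell$.
\end{abstract}

\section*{Notation}
\subsection*{Matroid notation}
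Matroids are finite and simple, and contractions are always simplified. \textit{Points}, \textit{lines} and \textit{planes} are flats of rank one, two and three. We write $|M|$ for the number of points of $M$, $xy$ for the line through distinct points $x$ and $y$, and $\langle\cdot\rangle$ for closure. Two lines are \textit{skew} if no plane contains both.

The class of matroids with no $(\ell+2)$-point line as a minor is denoted by $\U(\ell)$.

\subsection*{Projective notation}
A \textit{linear space} is a set of points with a family of subsets of size at least two, called lines, such that any two points lie on exactly one line. The projective geometry of rank $r$ over $\mathbb{F}_q$ is $\PG(r-1,q)$. It has $\theta_r(q)$ points, where
$$\theta_r(x)=1+x+\dots+x^{r-1}.$$

\section{Introduction}
\subsection{Excluding a line}
Our subject is the number of points that a geometry can have when all of its pencils are small. A matroid belongs to $\U(\ell)$ exactly when each flat of corank two lies in at most $\ell+1$ hyperplanes. How large can such a matroid be, given its rank?

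Covering the matroid by the lines through one point and using induction gives the basic estimate of Kung \cite{kung}:

\begin{theorem}[Kung]\label{theorem:kung}
If $\ell\geq 2$ and $M\in\U(\ell)$ has rank $r$ then $|M|\leq\theta_r(\ell)$.
\end{theorem}

Projective geometries attain this when $\ell$ is a prime power. For other $\ell$ the natural candidate is $\PG(r-1,q)$, where $q$ is the largest prime power below $\ell$, and Kung conjectured that it is optimal in large rank. Bonin and Kung \cite{BK} showed that for $\ell=6$ it is optimal as soon as $r\geq4$. For general $\ell$, Geelen and Nelson \cite{GN} proved:

\begin{theorem}[Geelen-Nelson]\label{theorem:GN}
Let $\ell\geq2$ and let $q$ be the largest prime power with $q\leq \ell$. There is an $r_0(\ell)$ such that every $M\in\U(\ell)$ of rank $r\geq r_0(\ell)$ satisfies $|M|\leq\theta_r(q)$.
\end{theorem}

Their argument starts from a large projective geometry minor, supplied by a theorem of Geelen and Kabell \cite{GK}, and needs the rank to be very large in terms of $\ell$. To our knowledge, there is no fixed rank $r\geq 4$ in which the maximum has been determined for all large $\ell$.

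Rank three is a problem of a different kind. Every projective plane of order $\ell$ belongs to $\U(\ell)$, so the same bound in rank three would imply the prime power conjecture for finite projective planes.

\subsection{Relation to embedding theorems}
To replace $\ell$ by $q$ one has to find a finite field in a matroid that is only known to have many points. When coordinates are given, results of this type belong to incidence geometry. Bourgain, Katz and Tao \cite{BKT} showed that small configurations over $\mathbb{F}_p$ have far fewer incidences than a finite projective plane, and Jones \cite{jones} gave an efficient quantitative proof using four pencils of lines. Lewko \cite{lewko} has recently obtained the sharp bound. All of these arguments use the ambient field.

Without coordinates, the closest results concern locally projective geometries. Kantor \cite{kantor} proved embedding theorems in rank at least five, and conjectured that a finite matroid of rank four in which any two planes meet in a line embeds in a modular matroid. Kahn \cite{kahn} obtained an embedding theorem in rank four by assuming a configuration condition, the bundle theorem. Metsch \cite{metsch} obtained one for geometries with $\ell+1$ planes on every line whose size is within $O(\ell^2)$ of $\theta_4(\ell)$.

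Our problem offers no local regularity. It also requires a larger tolerance, because $\theta_4(\ell)-\theta_4(q)$ is about $3(\ell-q)\ell^2$ and $\ell-q$ is unbounded.

\subsection{Results}
For all large $\ell$ we bring the threshold in Theorem \ref{theorem:GN} down to four:

\begin{theorem}\label{theorem:result}
Let $\ell\geq10^6$ and let $q$ be the largest prime power with $q\leq\ell$. If $M\in\U(\ell)$ has rank $r\geq4$ then
$$|M|\leq\frac{q^r-1}{q-1},$$
with equality if and only if $M\cong\PG(r-1,q)$.
\end{theorem}

Theorems \ref{theorem:GN} and \ref{theorem:result} together show that $r_0(\ell)$ may be taken to be an absolute constant, and that the bound holds for all but finitely many pairs $(\ell,r)$ with $\ell\geq 2$ and $r\geq4$. We do not settle the remaining pairs, all of which have $\ell<10^6$.

The main step is an embedding theorem that allows a fixed proportion of the points to be missing:

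\begin{theorem}\label{theorem:embed}
Let $\ell\geq10^6$ and let $M\in\U(\ell)$ have rank four and at least $0.999(\ell+1)^3$ points. Then for some prime power $q\leq\ell$ there is an injection of the points of $M$ into $\PG(3,q)$ such that three points are collinear if and only if their images are.
\end{theorem}

Coplanarity need not be preserved. Take the affine space $\mathbb{F}_q^3$ together with four points at infinity, no three collinear, and relax the circuit-hyperplane formed by these four points. The result lies in $\U(q+1)$ but not in $\U(q)$. This phenomenon does not occur in the locally projective setting, where we obtain a dense case of Kantor's conjecture:

\begin{corollary}\label{theorem:kantor}
Let $\ell\geq10^6$ and let $M$ have rank four and at least $0.999(\ell+1)^3$ points. If $M/x$ is a projective plane of order $\ell$ for every point $x$, then $\ell$ is a prime power and $M$ is a restriction of $\PG(3,\ell)$.
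\end{corollary}

\subsection*{A sketch of the proof}
The field will come from the theorem of Veblen and Young \cite{VY}. A linear space satisfies \textit{Veblen's axiom} if, whenever $o,a,y$ are not collinear, $a'$ is a third point of $oa$ and $u$ is a third point of $ay$, the line $a'u$ meets $oy$.

\begin{lemma}[Veblen-Young]\label{theorem:VY}
A finite linear space with at least two lines, which satisfies Veblen's axiom and has at least three points on each line, is either a projective plane or the linear space of $\PG(d,q)$ for some $d\geq3$ and prime power $q$.
\end{lemma}

To reach this situation we adapt the pencil argument of Jones \cite{jones}. He covers a point set by small pencils at three collinear centres and at a fourth centre off their line. Two pencils serve as coordinates and make the set a dense part of a Cartesian product. The other two then encode arithmetic operations.

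We also take three collinear centres $o,a,a'$, and use a plane $\Pi$ in place of the fourth centre. Lines through $a$ or $a'$ are labelled by their intersections with $\Pi$. In each plane through the three centres, the pencils at $o$ and $a$ then place the points in a Cartesian product, and the pencils at $o$ and $a'$ place them in the same product. Both placements nearly fill the union of these products. Comparing them gives a map, defined at most points, that preserves collinearity. In coordinates with $\Pi$ at infinity it would be a dilation or a translation.

There is no field in which to apply a sum-product estimate, so we use these maps to build one. Composing them shrinks their domains, but we show that the lost points can be recovered. The maps therefore give rise to a finite group, which acts on a slightly larger point set. That set satisfies Veblen's axiom.

Three classical ideas are also used. The maps are partial versions of central collineations (see Artin \cite{artin}). Recognising a point from its bundle of lines is the usual device in embedding theorems such as \cite{kahn}. The passage from partial maps to a group action is modelled on Weil's group chunk theorem \cite{weil}.

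\section{Proof of Theorem \ref{theorem:embed}}

Let $X$ be the point set of $M$ and put $t=\ell+1$. Since $M\in\U(\ell)$, a line has at most $t$ points and lies in at most $t$ planes, and within a plane at most $t$ lines pass through any point. By Theorem \ref{theorem:kung}, a plane has at most $t^2$ points, a point lies on at most $t^2$ lines, and
$$0.999t^3\leq|X|\leq t^3.$$
We use these facts, and the inequality $t^{-1/2}\leq 0.001$, without further comment.

A \textit{secant} of a set $D\subseteq X$ is a line containing at least two of its points. The next lemma, which is proved in the appendix, lets us detect planes using only lines.

\begin{lemma}\label{theorem:plane}
Let $Y\subseteq X$ with $|Y|\geq7t^{3/2}$. If each point of $Y$ lies on at most $2t$ secants of $Y$, then $Y$ spans a plane.
\end{lemma}

Call a plane \textit{$D$-rich} if it contains at least $7t^{3/2}$ points of $D$. Call $z\in D$ \textit{bad} for a line $L$ if $z\in L$ or the plane $\langle L,z\rangle$ is not $D$-rich. For every line $L$,
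\begin{equation}\label{eq:bad}
\#\{z\in D: z\text{ is bad for }L\}\leq t+7t^{5/2}\leq8t^{5/2}.
\end{equation}
Call $D$ \textit{large} if $|D|\geq0.8t^3$. A large set has the following properties, the first by (\ref{eq:bad}) and the others by pigeonholing.
\begin{itemize}
\item[(a)] Every line lies in at least three $D$-rich planes.
\item[(b)] Every point of $X$ lies on at least two secants of $D$.
\item[(c)] Every $D$-rich plane through a point $y\in X$ contains a secant of $D$ through $y$.
\end{itemize}

\subsection{Partial collineations}

A \textit{partial collineation} is a bijection $\sigma:D\to D'$ between subsets of $X$ such that three points of $D$ are collinear if and only if their images are. It is \textit{large} if $D$ is.

Such a map induces a bijection $L\mapsto L^\sigma$ from the secants of $D$ to those of $D'$. If $\pi$ is a $D$-rich plane, then Lemma \ref{theorem:plane} shows that $\sigma(\pi\cap D)$ spans a $D'$-rich plane $\pi^\sigma$. The same construction for $\sigma^{-1}$ takes $\pi^\sigma$ back to $\pi$, so distinct rich planes have distinct images. If a secant $L$ lies in $\pi$ then $L^\sigma\subseteq\pi^\sigma$.

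\subsubsection{The maximal extension}

\begin{lemma}\label{theorem:extend}
Every large partial collineation $\sigma:D\to D'$ extends to a partial collineation $\hat\sigma$ which contains all partial collineations extending $\sigma$. Moreover:
\begin{itemize}
\item[(i)] $\hat\sigma(y)=y'$ if and only if there are distinct secants $L_1,L_2$ of $D$ with $y\in L_1\cap L_2$ and $y'\in L_1^\sigma\cap L_2^\sigma$.
\item[(ii)] If $\hat\sigma(y)$ is defined and $\pi$ is a $D$-rich plane through $y$, then $\hat\sigma(y)\in\pi^\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $y\sim y'$ if there are secants $L_1,L_2$ as in (i). We claim that in this case $y'\in L^\sigma$ for \textit{every} secant $L$ of $D$ through $y$.

Say that a secant is \textit{good} if its image passes through $y'$. Suppose that a secant $L$ lies in two distinct $D$-rich planes $\pi_1,\pi_2$, each containing a good secant. Then $y'\in\pi_1^\sigma\cap\pi_2^\sigma=L^\sigma$, so $L$ is good. We apply this observation twice.

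Let $Z$ be the set of $z\in D$ such that $z\notin\langle L_1,L_2\rangle$, the line $yz$ is a secant, and $z$ is bad for neither $L_1$ nor $L_2$. Then $|D\setminus Z|\leq 2t^2+16t^{5/2}$. For $z\in Z$, the planes $\langle L_1,z\rangle$ and $\langle L_2,z\rangle$ show that $yz$ is good.

Now let $L$ be any secant through $y$. By (\ref{eq:bad}), more than $t^2$ points of $Z$ are not bad for $L$. So there are $z_1,z_2\in Z$ for which $\langle L,z_1\rangle$ and $\langle L,z_2\rangle$ are distinct $D$-rich planes. They contain the good secants $yz_1$ and $yz_2$ respectively, and the claim follows.

By the claim, $y$ determines $y'$. By symmetry $y'$ determines $y$, so $\sim$ is the graph of a partial bijection $\hat\sigma$. By (b) it contains every partial collineation extending $\sigma$, including $\sigma$ itself. Property (ii) follows from (c) and the claim.

Finally, three collinear points in the domain of $\hat\sigma$ lie on two distinct $D$-rich planes, by (a). By (ii) their images lie on two distinct planes, and so are collinear. The converse follows by symmetry.
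\end{proof}

\subsubsection{Recovering the domain}

\begin{lemma}\label{theorem:domain}
If $\sigma$ is a large partial collineation then $\hat\sigma$ is undefined at no more than $0.06t^3$ points of $X$.
\end{lemma}

\begin{proof}
A \textit{quadrangle} is a tuple $(a,b,c,d)$ of points with $a,b,c$ not collinear and $d\in\langle a,b,c\rangle\setminus\{c\}$. There are at most $t^{11}$ quadrangles. Call one \textit{open} if the lines $ab$ and $cd$ are disjoint.

Let $D$ be a large set, say $|D|=\delta t^3$, and let $y\in X$. Let $Q_y(D)$ be the set of quadrangles in $D^4$ that span a $D$-rich plane and have $ab\cap cd=\{y\}$. These sets are disjoint for different $y$.

By Cauchy-Schwarz, the number of ordered pairs of distinct points of $D\setminus\{y\}$ that are collinear with $y$ is at least
$$\frac{(|D|-1)^2}{t^2}-|D|\geq\delta^2t^4-2t^3.$$
Given one such pair $(a,b)$, at most $8t^{7/2}$ such pairs $(c,d)$ have $c$ bad for $ab$. Each of the others completes $(a,b)$ to an element of $Q_y(D)$. Hence
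\begin{equation}\label{eq:Q}
|Q_y(D)|\geq\left(\delta^2t^4-2t^3-8t^{7/2}\right)^2\geq(\delta^2-0.009)^2t^8.
\end{equation}

First take $D=X$ and sum over $y$. At least $0.999\cdot0.989^2\,t^{11}\geq0.977t^{11}$ quadrangles are not open, so at most $0.023t^{11}$ are open.

Next take $D$ to be the domain of $\sigma$, so that (\ref{eq:Q}) gives $|Q_y(D)|\geq0.398t^8$. The image under $\sigma$ of an element of $Q_y(D)$ is a quadrangle, since rich planes are sent to planes. If $\hat\sigma(y)$ is undefined then this quadrangle is open, by Lemma \ref{theorem:extend}(i). As $\sigma$ is injective, the number of such $y$ is at most $(0.023/0.398)t^3\leq0.06t^3$.
\end{proof}

\subsubsection{Three collinear pencils}

We now construct the maps described in the sketch.

\begin{lemma}\label{theorem:pencils}
Let $o,a,a'$ be distinct points on a line $L_0$ and let $u\in X\setminus L_0$. There is a partial collineation $\sigma$, with domain $D\subseteq X\setminus L_0$ of size at least $0.97t^3$, such that $\sigma(y)\in oy$ for all $y\in D$ and
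$$\hat\sigma(o)=o,\qquad\hat\sigma(a)=a',\qquad\hat\sigma(u)=u.$$
\end{lemma}

\begin{proof}
Take a line through $u$ that misses $a$ and $a'$. At least three planes through it have $0.99t^2$ or more points, since otherwise $|X|\leq0.99t^3+2t^2$. One of these, say $\Pi$, contains neither $a$ nor $a'$.

For each plane $\rho\supseteq L_0$, let $A_\rho$ be the set of lines of $\rho$ through $o$ other than $L_0$, and let $B_\rho=(\rho\cap\Pi)\setminus L_0$. Both sets have at most $t$ elements, so
$$W=\bigcup_{\rho\supseteq L_0}A_\rho\times B_\rho$$
has at most $t^3$. For each $y\notin L_0$ such that $ay$ meets $\Pi$, put
$$\phi_a(y)=(oy,\;ay\cap\Pi)\in W.$$
This map is injective, because $\phi_a(y)$ determines the distinct lines $oy$ and $ay$. Exactly $|\Pi|$ lines through $a$ meet $\Pi$, so at most $0.01t^2$ do not. Thus $\phi_a$ is defined on at least $|X|-0.01t^3-t\geq0.988t^3$ points. The same holds for the map $\phi_{a'}$ defined with $a'$ in place of $a$. Their images share at least $0.976t^3$ elements of $W$, and so
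$$\sigma=\phi_{a'}^{-1}\circ\phi_a$$
is a bijection $D\to D'$ with $|D|\geq0.97t^3$.

By construction $\sigma(y)\in oy$, so $\sigma$ and $\sigma^{-1}$ preserve each plane through $L_0$. Also $\sigma$ fixes every point of $\Pi\setminus L_0$, including $u$. For $v\in\Pi$ it sends $av\cap D$ into $a'v$.

We must show that $\sigma(L\cap D)$ is collinear for every secant $L$ of $D$. Suppose first that $L$ is skew to $L_0$. The flat $F=\langle a,L\rangle\cap\Pi$ has rank at most two, and
$$\sigma(L\cap D)\subseteq\langle a',F\rangle\cap\langle o,L\rangle.$$
The first flat on the right has rank at most three and contains $a'$, while the second does not contain $a'$. So their intersection has rank at most two, as required.

Next let $\pi$ be a $D$-rich plane not containing $L_0$, and let $y\in\pi\cap D$. Of the at most $t$ lines of $\pi$ through $y$, all but at most one are skew to $L_0$, since any exception lies in $\pi\cap\langle L_0,y\rangle$. An exceptional line has at most $t$ points. Hence $\sigma(y)$ lies on at most $2t$ secants of $\sigma(\pi\cap D)$, and by Lemma \ref{theorem:plane} this set spans a plane $\pi'$. Since planes through $L_0$ are preserved, $\pi'$ does not contain $L_0$. The same reasoning shows that $\sigma^{-1}(\pi'\cap D')$ spans a plane, which must be $\pi$. So $\pi\mapsto\pi'$ is injective.

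By (a), an arbitrary secant $L$ of $D$ lies in two distinct $D$-rich planes not containing $L_0$. Therefore $\sigma(L\cap D)$ lies in two distinct planes, and is collinear. Exchanging $a$ and $a'$ gives the same conclusion for $\sigma^{-1}$, so $\sigma$ is a partial collineation.

Secants through $o$ are sent to themselves, and secants through $a$ are sent to lines through $a'$. By (b) and Lemma \ref{theorem:extend}(i) we have $\hat\sigma(o)=o$ and $\hat\sigma(a)=a'$.
\end{proof}

\subsection{Completing the space}

\subsubsection{The group}

Let $\Gamma$ be the set of large partial collineations that have no proper extension. By Lemma \ref{theorem:domain}, a composite of at most three elements of $\Gamma$ is defined on at least $(0.999-0.18)t^3$ points, and so is large. We may therefore define
$$gh=\widehat{g\circ h}\qquad(g,h\in\Gamma).$$
Both $(fg)h$ and $f(gh)$ are maximal extensions of $f\circ g\circ h$, so they are equal by Lemma \ref{theorem:extend}. The identity map of $X$ is an identity for this product, and inverse maps are inverses. Thus $\Gamma$ is a finite group.

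Declare $(g,x),(h,y)\in\Gamma\times X$ to be equivalent if $h^{-1}g$ is defined at $x$ and takes the value $y$ there. This is an equivalence relation, because products extend composites. Let $P$ be the set of classes. The group $\Gamma$ acts on $P$ by left multiplication in the first coordinate, and we regard $X$ as a subset of $P$ by identifying $x$ with the class of $(1,x)$. For $x\in X$, the point $gx$ lies in $X$ exactly when the partial map $g$ is defined at $x$, and then $gx=g(x)$.

Each point of $X$ is joined to at most $t^2$ others by two-point lines. So for distinct $a,a'\in X$ there is a third point $z\in X$ with
\begin{equation}\label{eq:thick}
|az|\geq3\quad\text{and}\quad|a'z|\geq3.
\end{equation}
By Lemma \ref{theorem:pencils}, the points $a,z,a'$ lie in one orbit. Every orbit meets $X$, so $\Gamma$ is transitive on $P$.

It follows that for uniformly random $g\in\Gamma$ and any fixed $x\in P$, the point $gx$ is uniformly distributed on $P$. By Lemma \ref{theorem:domain},
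$$\frac{|X|^2}{|P|}=\mathbb{E}\,\#\{x\in X:gx\in X\}\geq|X|-0.06t^3\geq0.93|X|,$$
that is,
\begin{equation}\label{eq:dense}
|X|\geq0.93|P|.
\end{equation}
By the union bound, \textit{any five points of $P$ can be moved into $X$ by a single element of $\Gamma$}.

\subsubsection{Veblen's axiom}

Call three distinct points of $P$ collinear if some $g\in\Gamma$ moves them to a collinear triple in $X$. If $h$ also moves them into $X$, then the partial collineation $hg^{-1}$ takes the first image to the second, so the second is collinear too. This notion is therefore $\Gamma$-invariant, and agrees on $X$ with collinearity in $M$.

If two triples among four points of $P$ are collinear then all four triples are, as one sees by moving the points into $X$. So $P$ is a linear space, and $\Gamma$ acts on it by collineations.

\begin{lemma}\label{theorem:veblen}
The space $P$ satisfies Veblen's axiom, and each of its lines has at least three points.
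\end{lemma}

\begin{proof}
Let $o,a,y,a',u$ be as in the axiom. We may assume that all five lie in $X$. Take $\sigma$ from Lemma \ref{theorem:pencils} and put $g=\hat\sigma\in\Gamma$. Since $y\in au$, $ga=a'$ and $gu=u$, the point $gy\in P$ lies on $a'u$. It suffices to show that it also lies on $oy$.

Choose $h\in\Gamma$ moving $o,y,gy$ into $X$, and write $o_1=ho$ and $y_1=hy$. The partial collineation $\tau=h\circ\sigma\circ h^{-1}$ has a domain $E$ of size at least $(0.97-0.12)t^3$. So it is large, and $\hat\tau=hgh^{-1}$. In particular $\hat\tau$ is defined at $y_1$, with value $hgy$.

For each $z\in E$ we have $\tau(z)\in o_1z$. Hence $\pi^\tau=\pi$ for every $E$-rich plane $\pi$ through $o_1$. By (a) there are two such planes containing the line $o_1y_1$, and by Lemma \ref{theorem:extend}(ii) both contain $hgy$. So $hgy\in o_1y_1$, and applying $h^{-1}$ gives $gy\in oy$.

For the second assertion it is enough to consider a line $aa'$ with $a,a'\in X$. Take $z$ as in (\ref{eq:thick}). If $z\in aa'$ we are done. Otherwise, join a third point of $az$ to a third point of $a'z$. By Veblen's axiom this line meets $aa'$, and it contains neither $a$ nor $a'$.
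\end{proof}

\subsection{Concluding the proof}

By Lemmas \ref{theorem:VY} and \ref{theorem:veblen}, $P$ is a projective plane or a higher-dimensional projective space. Let its lines have $q+1$ points. By (\ref{eq:dense}) and averaging over $\Gamma$, some line has at least $0.93(q+1)$ points in $X$, so $q+1\leq1.1t$. Counting along the lines through a point of $X$ gives $q\geq(|X|-1)/t^2\geq0.99t$. Since $0.999t^3\leq|P|\leq1.1t^3$, the dimension is three. Hence $q$ is a prime power and $P=\PG(3,q)$.

It remains to show that $q\leq\ell$. By (\ref{eq:dense}), some plane $H$ of $P$ has at most $0.07|H|$ points outside $X$. Put $Y=H\cap X$. As $q+1\leq 2t$, Lemma \ref{theorem:plane} shows that $Y$ spans a plane of $M$.

Fewer than $q$ lines of $H$ meet $Y$ in exactly one point, because $q$ such lines would cover at least $q^2-\binom{q}{2}>0.07|H|$ points of $H\setminus X$. So some $x\in Y$ lies on none of them. All $q+1$ lines of $H$ through $x$ are then secants of $Y$. They give $q+1$ concurrent coplanar lines of $M$, and so $q+1\leq t$. This proves Theorem \ref{theorem:embed}.

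\section{Proofs of Theorem \ref{theorem:result} and Corollary \ref{theorem:kantor}}

\subsection{The density bound}

Keep $t=\ell+1$, and now let $q$ be the largest prime power with $q\leq\ell$. Schoenfeld \cite{schoenfeld} proved that the interval $(x,x+x/16597)$ contains a prime whenever $x\geq2{,}010{,}760$. Consecutive primes below $4\cdot10^6$ differ by at most $148$ (see \cite{LP}). Using the first fact for $t\geq3\cdot10^6$ and the second for smaller $t$, we get $q\geq(1-1/5000)t$. Hence
\begin{equation}\label{eq:primes}
q^3\geq q^5/\ell^2\geq0.999t^3.
\end{equation}

Let $M\in\U(\ell)$ have rank $r\geq4$ and $|M|\geq\theta_r(q)$. We show by induction on $r$ that $|M|=\theta_r(q)$ and that every line has exactly $q+1$ points.

If $r=4$ then by (\ref{eq:primes}) Theorem \ref{theorem:embed} embeds the points of $M$ in $\PG(3,q')$ for some $q'\leq q$. Comparing sizes, $q'=q$ and the embedding is onto.

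Suppose that $r\geq5$. Let $L$ be any line and $\pi$ a plane containing it. The rank-four flats containing $\pi$ cover $M$, and their number is
$$|M/\pi|\leq(\ell/q)^2\,\theta_{r-3}(q).$$
This follows from Theorem \ref{theorem:kung} if $r\leq6$ and from the induction hypothesis if $r\geq7$. As $\theta_r(q)\geq q^3\theta_{r-3}(q)$, one of these flats has at least $q^5/\ell^2$ points. By (\ref{eq:primes}) we may apply Theorem \ref{theorem:embed} to it, and so $|L|\leq q+1$.

For any point $x$, the induction hypothesis now gives
$$|M|\leq1+q|M/x|\leq1+q\theta_{r-1}(q)=\theta_r(q).$$
Equality must hold, so every line through $x$ has $q+1$ points. This completes the induction.

To identify $M$, let $F\subset F'$ be flats of consecutive ranks. Joining a point of $F'\setminus F$ to the points of $F$ shows that $|F'|\geq1+q|F|$. Since $|M|=\theta_r(q)$, every flat of rank $j$ therefore has exactly $\theta_j(q)$ points. In particular every plane is a projective plane, so Veblen's axiom holds. By Lemma \ref{theorem:VY} the linear space of $M$ is that of $\PG(r-1,q)$. Each flat of $M$ is a projective subspace, which by its size has the same rank, and so $M\cong\PG(r-1,q)$.

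Conversely $\PG(r-1,q)\in\U(q)\subseteq\U(\ell)$. This proves Theorem \ref{theorem:result}.

\subsection{Locally projective geometries}

Let $M$ be as in Corollary \ref{theorem:kantor}, with point set $X$. Each line lies in $\ell+1$ planes, so $M\in\U(\ell)$, and Theorem \ref{theorem:embed} places $X$ in $P=\PG(3,q)$ for some $q\leq\ell$.

Fix $x\in X$. It lies on $\ell^2+\ell+1$ lines of $M$, so $q=\ell$ and every line of $P$ through $x$ is a secant of $X$. Thus $M/x$ and $P/x$ are projective planes of order $q$ on the same set. It suffices to show that they coincide for every $x$, since coplanarity is then the same in $M$ and in $P$.

By Lemma \ref{theorem:plane}, a plane of $P$ through $x$ with at least $7t^{3/2}$ points of $X$ gives a line of both $M/x$ and $P/x$. There are fewer than $q$ other planes through $x$. Indeed $q$ of them would cover at least
$$q\left(q^2-7t^{3/2}\right)-\binom{q}{2}(q+1)>\frac{q^3}{3}$$
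points of $P\setminus X$, whereas $|P\setminus X|\leq0.001t^3$. So fewer than $q$ lines of $P/x$ fail to be lines of $M/x$.

Suppose that some line $\lambda$ of $M/x$ is not a line of $P/x$. Its $q+1$ points are then not collinear in $P/x$. By the de Bruijn-Erd\H{o}s theorem \cite{dBE}, that $m$ non-collinear points of a linear space span at least $m$ lines, they span at least $q+1$ lines of $P/x$. None of these is a line of $M/x$, since each shares two points with $\lambda$. This contradiction proves the corollary.

\section*{Appendix: Proof of Lemma \ref{theorem:plane}}

Since $|Y|>t$, the set $Y$ has rank at least three. Suppose that it has rank four. For any plane $\pi$ there is then a point $y\in Y\setminus\pi$, and the lines joining $y$ to the points of $\pi\cap Y$ are distinct secants of $Y$. Hence
\begin{equation}\label{eq:small}
|\pi\cap Y|\leq2t\quad\text{for every plane }\pi.
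\end{equation}

Fix distinct $x,x'\in Y$. Let $Y_1$ be the set of $z\in Y$ off the line $xx'$ for which $xz$ contains more than $\sqrt{2t}$ points of $Y\setminus\{x\}$. There are at most $2t$ secants through $x$, so
$$|Y_1|\geq7t^{3/2}-t-(2t)^{3/2}\geq(2t)^{3/2}.$$
There are also at most $2t$ secants through $x'$, so one of them, say $L$, contains at least $\sqrt{2t}$ points of $Y_1$. This line does not pass through $x$. The lines $xz$ with $z\in L\cap Y_1$ are therefore distinct, and they all lie in the plane $\langle x,L\rangle$. Together they contain more than $2t$ points of $Y$, contradicting (\ref{eq:small}).

\end{document}
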